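\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{de}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\out}{\mathrm{out}}

\title{Finite-Time Blow-up of Potential Vorticity Patches\\ for the Two-Dimensional Semi-Geostrophic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent On the two-dimensional torus, the semi-geostrophic equations are a fully nonlinear counterpart of the Euler equations. If the potential vorticity is bounded above and below, no discontinuity of the wind can form, and one may hope that the global regularity theory of the Euler equations carries over. We show that it fails for vortex patches. We prove local well-posedness for strong solutions whose potential vorticity jumps across a $C^{1,\al}$ curve. For every small $\al$ we then construct such a solution whose wind gradient becomes infinite in finite time. There is no boundary and no force, the potential vorticity stays bounded above and below, and its jump may be arbitrarily small. The curve remains uniformly $C^{1,\al}$, and the singularity forms at a single point.
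\end{abstract}

\section{Introduction}

The semi-geostrophic equations (SG) are a balanced model of rotating flow, valued in meteorology because they produce fronts \cite{HB,Hos}. On $\T^2=\R^2/\mathbb Z^2$, in geostrophic coordinates, they form the active scalar equation
\begin{equation}\label{SG}
\partial_t\rho+U\cdot\nabla\rho=0,\qquad U=J(X-\nabla\varphi),\qquad \det D^2\varphi=\rho .
\end{equation}
Here $J$ is the rotation by $\pi/2$, the potential $\varphi$ is convex, and $\varphi-|X|^2/2$ is periodic. The density $\rho$ has mean one and is the reciprocal of the potential vorticity.

Lisai and Wilkinson \cite{LW} constructed local classical solutions of SG with constant potential vorticity in a layer, and pointed to breakdown in finite time as the behaviour to expect. The classical scenario for breakdown \cite{HB} takes place on a rigid boundary. The torus has none. If $\rho$ is bounded above and below, Caffarelli's regularity theory keeps the wind H\"older continuous for all time; see \cite{ACDF,Fig}. Moreover, linearising the last equation of \eqref{SG} at $\rho=1$ gives the two-dimensional Euler equations. For those equations, smooth solutions are global, solutions with bounded vorticity are unique, and $C^{1,\al}$ vortex patches keep a Lipschitz velocity for all time. It is natural to ask which of these three theorems survive for \eqref{SG}.

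In this paper we show that the third does not. Strong solutions of SG can blow up in the interior of the fluid, in two dimensions, with non-degenerate potential vorticity.

\subsection{The equations in physical and Lagrangian coordinates}

The Legendre transform $P$ of $\varphi$ is the generalised pressure, and $J(\nabla P-x)$ is the geostrophic wind. In Eulerian coordinates SG reads
\begin{equation}\label{Eul}
\partial_t\nabla P+D^2P\,u=J(\nabla P-x),\qquad \dv u=0 .
\end{equation}
If $F$ is the flow of $U$, then \eqref{SG} takes the Lagrangian form
\begin{equation}\label{Lag}
\partial_tF=J(F-f),\qquad f=\nabla\varphi(F,t),\qquad \det\nabla f=\rho_0,\qquad F(\cdot,0)=\id .
\end{equation}
For the solutions considered below, $F$ and $f$ are bi-Lipschitz and $\partial_tf$ is Lipschitz. Hence $P\in C^{1,1}$ is uniformly convex, $u=\partial_tf\circ f^{-1}$ is Lipschitz, and \eqref{Eul} holds almost everywhere.

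\subsection{Review of earlier work}

Global weak solutions were constructed by Benamou and Brenier \cite{BB} in geostrophic coordinates and by Cullen and Feldman \cite{CF} in Lagrangian coordinates. Ambrosio, Colombo, De Philippis and Figalli \cite{ACDF} obtained global weak solutions of \eqref{Eul} on $\T^2$ for densities bounded above and below.

For strong solutions the general theory is local in time. Loeper \cite{Loe} developed the analogy with the Euler equations. He proved local existence for Dini continuous densities and uniqueness for H\"older continuous ones. Further local results are due to Cheng, Cullen and Feldman \cite{CCF} and Silini \cite{Sil}, and weak--strong uniqueness to Feldman and Tudorascu \cite{FT}. More recently, Armegioiu \cite{Arm} studied the Euler limit, and Mooney and Sen \cite{MS} studied uniformly rotating solutions. We know of no earlier singularity formation result for \eqref{SG} on $\T^2$ with density bounded above and below.

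The patch theorem for the Euler equations is due to Chemin \cite{Che}; see also Bertozzi and Constantin \cite{BC}. Patches are natural for SG as well, since a jump of potential vorticity is the standard idealisation of the tropopause \cite{HB}.

On the elliptic side, Wang \cite{Wang} showed that solutions of the Monge--Amp\`ere equation with bounded positive right-hand side need not be $C^{1,1}$. The singular states reached below have the anisotropic scaling of his examples. Our task is to show that the evolution reaches such a state from a regular one.

\subsection{Main result}

Let $\Gamma\subset\T^2$ be a simple closed curve bounding a disc $\Omega$. We write $C^\al_\Gamma$ for the functions that are uniformly $\al$-H\"older on each side of $\Gamma$.

\begin{de}
Let $0<\al<1$. A \emph{regular state} is a triple $(\Gamma,\rho,\varphi)$ in which $\Gamma$ is of class $C^{1,\al}$, $\rho\in C^\al_\Gamma$ has $\inf\rho>0$, and the potential $\varphi$ of $\rho$ lies in $C^{1,1}$ with $D^2\varphi\in C^\al_\Gamma$.

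A \emph{regular solution} is a solution of \eqref{Lag} with two properties. First, $F-\id$ and $f-\id$ are $C^1$ in time with values in the periodic Lipschitz maps with gradient in $C^\al_{\Gamma_0}$. Second, $(F(\Gamma_0),\rho_0\circ F^{-1},\varphi)$ is a regular state at each time.
\end{de}

\begin{thm}[Local well-posedness]\label{thm:lwp}
Every regular state is the initial value of a unique maximal regular solution.
\end{thm}

\begin{thm}[Finite-time blow-up]\label{thm:main}
There is $\e_0>0$ with the following property. Let $0<\e\le\e_0$ and $0<\al\le\e^3/4$. Then there is a regular state such that $\Gamma_0$ is smooth except at one point, $\rho_0$ is smooth on each side of $\Gamma_0$ and jumps across it by the factor $1-\e$, and the maximal regular solution has a finite lifespan $T_*$. Moreover:
\begin{itemize}
\item[(i)] $\|D^2\varphi(t)\|_{L^\infty}\to\infty$ and $\|D^2P(t)\|_{L^\infty}\to\infty$ as $t\uparrow T_*$;
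\item[(ii)] the curves $\Gamma_t$, $t<T_*$, are uniformly embedded and uniformly $C^{1,\al}$;
\item[(iii)] there is a particle path $\gamma(t)\in\Gamma_t$ such that, for every $r>0$, $D^2\varphi$ is bounded on $\{|X-\gamma(t)|\ge r,\ t<T_*\}$.
\end{itemize}
\end{thm}

The theorem does not settle global regularity for H\"older continuous densities; see Section \ref{sec:close}.

The mechanism is as follows. Suppose that, in suitable units, the density is $1-\e$ above the graph of $\zeta$ and $1$ below it. Let $m$ be the second derivative of the potential along the graph. Linear theory predicts $m\approx B_{11}+\frac\e2(-\partial^2)^{1/2}\zeta$, where $B$ is the Hessian of the surrounding flow. If $\zeta'(a)=\sigma\operatorname{sgn}(a)|a|^\al$ with $\sigma=\pi\al/\e$, this gives
\begin{equation}\label{heur}
m(a)\approx B_{11}-1+|a|^\al .
\end{equation}
A background shear makes $B_{11}$ decrease, so $m(0)$ reaches zero. In the Euler equations nothing happens at that moment. In SG the determinant is prescribed, so the normal second derivative is at least of order $1/m$, and it blows up.

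The work is to justify \eqref{heur} while the ellipticity degenerates. The correct measure of nonlinearity is $\zeta'/m$, which by \eqref{heur} stays of size $\sigma$. It is small because the fall of $m$ is spread over about $1/\al$ dyadic scales.

Using a small H\"older exponent in this way is an idea of Elgindi \cite{Elg}. The partial Legendre transform and the Campanato iteration that we use are classical. The local theory follows the Lagrangian method of Ebin and Marsden \cite{EM}; a Lagrangian implicit function argument was used for SG in \cite{CCF}.

\subsection{Organisation of the paper}

Section \ref{sec:der} defines the data and derives the equations near the patch. Section \ref{sec:stat} proves \eqref{heur} as an a priori estimate at a fixed time. Section \ref{sec:blow} proves Theorem \ref{thm:main}, and Section \ref{sec:close} discusses extensions and open questions. The Appendix contains the local theory.

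\section{Derivation of the Equations near the Patch}\label{sec:der}

We use small parameters $\delta,\e,\al,h,\lambda$, chosen in this order, with $\al\le\e^3/4$. We put
\[
\sigma=\pi\al/\e\le\e^2 .
\]
Unless we say otherwise, the constants $C$, $c$ and those in $O(\cdot)$ are independent of all these parameters.

\subsection{The background flow and the initial data}

Let $\bar\rho(X_2)$ be smooth, positive, even and $1$-periodic, with mean one, and equal to $h^2$ for $|X_2|\le\frac14$. Its potential is
\[
\bar\varphi=\tfrac12X_1^2+\int_0^{X_2}\!\!\int_0^s\bar\rho .
\]
The pair $(\bar\rho,\bar\varphi)$ is a steady shear solution of \eqref{SG}. In the strip $|X_2|\le\frac14$ its Hessian is $A_0=\diag(1,h^2)$.

Fix a smooth closed convex curve $\bar Y(a)$ in the closed upper half-plane, parametrised by arclength, with $\bar Y(a)=(a,0)$ for $|a|\le3$. Fix a smooth cutoff $\chi_0$ supported in $(-3,3)$ and equal to $1$ on $[-2,2]$. Put
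\[
Y^0(a)=\bar Y(a)+\frac{\sigma}{1+\al}|a|^{1+\al}\chi_0(a)\,e_2,\qquad
N=\begin{pmatrix}h^{1/2}&0\\0&h^{-1/2}\end{pmatrix},\qquad
K=\begin{pmatrix}2&0\\ \frac12&\frac12\end{pmatrix}.
\]
Let $\Gamma_0$ be the curve $\lambda NKY^0$, and let $\Omega_0$ be its interior. Fix a smooth $\beta\ge0$ of integral one on $\T^2$ that vanishes for $|X_2|\le\frac14$. For $0\le\e'\le\e$ define
\begin{equation}\label{data}
\rho_0^{\e'}=\bar\rho-\e'h^2\big(\mathbf 1_{\Omega_0}-|\Omega_0|\beta\big).
\end{equation}
The datum of Theorem \ref{thm:main} is $\rho_0=\rho_0^\e$. The intermediate values of $\e'$ serve to show that its potential is regular.

We need to record that the solution is smoother away from one point.

\begin{de}
Let $\al<\frac12$ and $O\in\Gamma$. The \emph{vertex norm} of a function $g$ is
\[
\|g\|_{C^\al_\Gamma}+\sup_{r>0}r^{1/2-\al}[g]_{1/2,\{|X-O|\ge r\}},
\]
where the H\"older seminorm is taken on each side of $\Gamma$ separately. A regular state \emph{has vertex $O$} if $\rho$, $D^2\varphi$ and the unit tangent of $\Gamma$ have finite vertex norm.
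\end{de}

By Proposition \ref{pr:local}, this class is also preserved for a short time, the vertex being carried by the flow.

\subsection{Coordinates that follow the vertex}

Consider a regular solution starting from $\Gamma_0$, and let $\gamma(t)=F(0,t)$. We introduce coordinates $Y$ by
\[
X=\gamma(t)+\lambda G(t)Y,\qquad G(t)=e^{tJ}NK\begin{pmatrix}1&0\\ \varsigma(t)&1\end{pmatrix}.
\]
Let $Y(a,t)$ be the position of the particle that starts at $Y^0(a)$, and let a prime denote $\partial_a$. We choose $\varsigma(t)$ so that $Y_2'(0,t)=0$. This is possible as long as $Y_1'(0,t)\ne0$. Define
\[
\phi(Y)=\frac{\varphi(X)-\varphi(\gamma)-\nabla\varphi(\gamma)\cdot(X-\gamma)}{h\lambda^2},\qquad (p,q)=\nabla\phi,\qquad B=h^{-1}G^TA_0G .
\]
Then $\det D^2\phi=\varrho:=\rho/h^2$, and $B$ is the Hessian of the background in these units. On the part $|a|\le2$ of the curve we set
\[
m=p'/Y_1',\qquad \mu=m(0).
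\]
Since $Y_2'(0)=0$, the number $\mu$ is the value of $\phi_{11}$ at the origin, taken from either side. In particular $\mu>0$.

\begin{lem}\label{lem:motion}
In the time variable $\tau=t/h$,
\begin{equation}\label{motion}
\partial_\tau Y=h^2\,(q,\ \mu Y_1-p).
\end{equation}
As long as $\tau\le4$ and $\mu\le6$, the matrix $B$ stays in a fixed compact set $\mathcal B$ of positive definite matrices, and
\begin{equation}\label{B11}
B_{11}=(2-\tau/2)^2+\tfrac14+O(h^2).
\end{equation}
\end{lem}

\begin{proof}
We have $\nabla\varphi(X)-\nabla\varphi(\gamma)=h\lambda G^{-T}\nabla\phi$, and $JG^{-T}=GJ$ because $\det G=1$. So \eqref{SG} gives
\[
\partial_tY=-hJ\nabla\phi-(\partial_t\varsigma)Y_1e_2 .
\]
Differentiating the second component in $a$ at $a=0$ yields $\partial_t\varsigma=-h\mu$. This proves \eqref{motion}, and shows that $\varsigma=O(h^2)$.

Next, $A_0=hN^{-2}$, so $B=(N^{-1}G)^TN^{-1}G$. Finally
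\[
N^{-1}e^{h\tau J}N=\begin{pmatrix}1&-\tau\\0&1\end{pmatrix}+O(h^2),
\]
so that $N^{-1}Ge_1=(2-\tau/2,\frac12)+O(h^2)$.
\end{proof}

Thus $B$ changes by an amount of order one while the curve should move only by $O(h^2)$. This is the purpose of the strip of low density.

\subsection{The partial Legendre transform}

The potential $\phi$ is $C^{1,1}$ and uniformly convex, so $Y\mapsto(p,y):=(\phi_1(Y),Y_2)$ is a bi-Lipschitz map of the plane. Write $Y_1=\xi(p,y)$. The chain rule gives
\begin{equation}\label{hess}
\phi_{11}=\frac1{\xi_p},\qquad \phi_{12}=-\frac{\xi_y}{\xi_p},\qquad \phi_{22}=\varrho\,\xi_p+\frac{\xi_y^2}{\xi_p},
\end{equation}
and $q_p=-\xi_y$, $q_y=\varrho\,\xi_p$. Hence $\xi$ is a weak solution of
\begin{equation}\label{hod}
\partial_p(\varrho\,\xi_p)+\xi_{yy}=0 .
\end{equation}
This equation is uniformly elliptic however degenerate $D^2\phi$ may be. Along the curve, with one-sided values of $\varrho$ and $\nabla\xi$,
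\begin{equation}\label{trace}
Y_1'=\xi_p\,p'+\xi_yY_2',\qquad q'=-\xi_y\,p'+\varrho\,\xi_pY_2' .
\end{equation}

We shall use the Schauder estimate for transmission problems; see \cite{XB} and \cite[Chapter 3]{LU}.

\begin{lem}\label{lem:T}
Let $0<b<1$, and let $\Gamma$ be a $C^{1,b}$ curve in an open set $\mathcal O$. Let $\mathbf a$ be a uniformly elliptic matrix, not necessarily symmetric, and let $\mathbf a,\mathbf g\in C^b_\Gamma(\mathcal O)$. If $w\in H^1(\mathcal O)$ solves $\dv(\mathbf a\nabla w)=\dv\mathbf g$, then for $\mathcal O'\Subset\mathcal O$,
\[
\|\nabla w\|_{C^b_\Gamma(\mathcal O')}\le C\big(\|\nabla w\|_{L^2(\mathcal O)}+\|\mathbf g\|_{C^b_\Gamma(\mathcal O)}\big).
\]
The constant depends only on $b$, the two sets, the $C^{1,b}$ character of $\Gamma$, and the ellipticity and norm of $\mathbf a$.
\end{lem}

\section{Properties of the Potential near the Vertex}\label{sec:stat}

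Time is fixed in this section. For a function $g$ of the label $a$ and for $0<r\le1$, put
\[
|g|_r=\sup|g|+r^{1/2}[g]_{1/2}\quad\text{on }\{r/2\le|a|\le2r\},
\]
the seminorm being taken on each of the two intervals. Let $|g|_\out$ be the $C^{1/2}$ norm on $\{|a|\ge1\}$, and put
\[
M(a)=\mu+|a|^\al .
\]
We consider a regular state with vertex $Y(0)=0$, written in the coordinates of Section \ref{sec:der}, under three hypotheses. They concern the far field, the geometry of the curve, and the potential.
\begin{itemize}
\item[(F)] $B\in\mathcal B$, and on $\{|Y|\le R\}$ we have $\varrho=1-\e'\mathbf 1_\Omega$ and $|\nabla\phi-BY|\le\e R$. Here $0\le\e'\le\e$.
\item[(G)] $|(Y-Y^0)'|_\out\le\sigma^2$, and for all $r\le1$,
\[
|Y_1'-1|_r\le\sigma^2,\qquad |(Y_2-Y_2^0)'|_r\le\sigma^2r^\al .
\]
\item[(S)] $\mu\le6$, $\ \frac14\le m/M\le4$ for $|a|\le2$, and for all $r\le1$,
\[
|p'-(BY')_1|_\out\le\delta,\qquad |m/m(r)-1|_r\le\delta .
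\]
\end{itemize}
The next theorem is the main estimate. Its constant does not depend on how small $\mu$ is.

\begin{thm}\label{thm:stat}
Assume (F), (G) and (S), where $\e\le\delta$, and $\delta$ and $1/R$ are smaller than an absolute constant. Then for all $r\le1$,
\begin{gather}
\Big|\mu-B_{11}+\frac{\e'}\e\Big|\le C\delta,\qquad \Big|m-\mu-\frac{\e'}\e|a|^\al\Big|_r\le C\delta r^\al,\label{C1}\\
|p'-(BY')_1|_\out+|m/m(r)-1|_r\le C\e,\qquad |q'|_\out+|q'|_r\le C/\e.\label{C2}
\end{gather}
On $\{r\le|Y|\le cR\}$, $D^2\phi$ is bounded in terms of $\e$ and $r$. On $\{|Y|\le cR\}$, its vertex norm is bounded in terms of $\e$, $\al$, $R$ and a positive lower bound for $\mu$.
\end{thm}

\subsection{Estimates away from the vertex}

By (S), $m$ changes by a factor $1+O(\delta)$ when $a$ is doubled or changes sign, and $m(1)=B_{11}+O(\delta)$. Integrating $p'=mY_1'$ from $p(0)=0$ gives
\begin{equation}\label{pa}
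p(a)=a\,m(a)(1+O(\delta))\quad\text{for }|a|\le2 .
\end{equation}
It also gives $|p-(BY)_1|\le C\delta$ on the whole curve.

Let $\Gamma^*$ and $\Omega^*$ be the images of the curve and of the patch in the $(p,y)$-plane. They lie in a ball of fixed radius. At any fixed distance from the origin, $\Gamma^*$ is a small $C^{1,1/2}$ perturbation of a linear image of $\bar Y$. For some fixed $r_0>0$, the part of $\Gamma^*$ in the ball $\mathbb B_{2r_0}$ is a graph $y=\eta(p)$, and $\Omega^*$ lies above it. Here $\mathbb B_r$ is the ball of radius $r$ about the origin.

Let $\xi^B=(p-B_{12}y)/B_{11}$ be the function that corresponds to the background.

\begin{lem}\label{lem:out}
We have $\|\nabla(\xi-\xi^B)\|_{L^2(\mathbb B_{2r_0})}\le C\e$. For each fixed $r>0$, and $\delta$ small depending on $r$, the $C^{1/2}_{\Gamma^*}$ norm of $\nabla(\xi-\xi^B)$ on $\mathbb B_{cR}\setminus\mathbb B_r$ is at most $C_r\e$.
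\end{lem}

\begin{proof}
By (F), the image of $\{|Y|\le R\}$ contains a ball $\mathbb B_{4cR}$, on which $|\xi-\xi^B|\le C\e R$. Let $H$ be harmonic in this ball with the same boundary values as $\xi$. Then $|\nabla(H-\xi^B)|\le C\e$ on $\mathbb B_{2cR}$. By \eqref{hod},
\[
\dv\big(\diag(\varrho,1)\nabla(\xi-H)\big)=\e'\,\partial_p(\mathbf 1_{\Omega^*}H_p).
\]
Testing with $\xi-H$ gives $\|\nabla(\xi-H)\|_{L^2}\le C\e$. So $\nabla(\xi-\xi^B)$ is $O(\e)$ in $L^2$ on each unit ball in $\mathbb B_{2cR}$. Now apply Lemma \ref{lem:T} to $\xi-\xi^B$, with $\mathbf g=\e'B_{11}^{-1}\mathbf 1_{\Omega^*}e_1$.
\end{proof}

\subsection{Approximation by linear functions at every scale}

Let $\kappa\in(0,\frac14)$ be a small absolute constant, fixed in the proof of Lemma \ref{lem:exc}; the constants $C$ may depend on it. Put $r_k=\kappa^kr_0$, define $a_k>0$ by $p(a_k)=r_k$, and set
\[
M_k=M(a_k),\qquad s_k=\sigma a_k^\al/M_k\le\sigma .
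\]
The number $s_k$ is the size of the slope of $\Gamma^*$ at scale $r_k$. Indeed $\eta_p=Y_2'/(mY_1')$, and $|a|^\al/M(a)$ increases with $|a|$. So (G), (S) and \eqref{pa} give
\begin{equation}\label{geo1}
a_{k+1}=\kappa a_k(1+O(\delta)),\qquad |\eta_p|\le Cs_k\quad\text{for }|p|\le r_k .
\end{equation}
On the two intervals $r_{k+1}/100\le|p|\le r_k$ they give
\begin{equation}\label{geo2}
\eta_p=\frac{\sigma a_k^\al}{m(a_k)}\big(\operatorname{sgn}p+O(\delta)\big),\qquad r_k^{1/2}[\eta_p]_{1/2}\le Cs_k .
\end{equation}
In particular,
\begin{equation}\label{geo3}
M_k-M_{k+1}=a_k^\al-a_{k+1}^\al=\al\log(1/\kappa)\,a_k^\al\,(1+O(\delta)).
\end{equation}

We flatten the curve by setting $z=y-\eta(p)$. In the variables $(p,z)$, equation \eqref{hod} becomes
\begin{equation}\label{flat}
\dv\big((\mathbf a_0+\mathbf b)\nabla\xi\big)=0,\qquad
\mathbf a_0=\begin{pmatrix}\varrho&0\\0&1\end{pmatrix},\qquad
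\mathbf b=\varrho\begin{pmatrix}0&-\eta_p\\-\eta_p&\eta_p^2\end{pmatrix},
\end{equation}
where $\varrho=1-\e'$ for $z>0$ and $\varrho=1$ for $z<0$. The function $y=z+\eta(p)$ is an exact solution of \eqref{flat}.

Still in these variables, define the excess
\[
E_k=\min_{c,d\in\R}\Big(r_k^{-2}\int_{\mathbb B_{r_k}}|\nabla(\xi-cp-dy)|^2\Big)^{1/2},
\]
and let $(c_k,d_k)$ be the minimiser. Comparing the minimisers on $\mathbb B_{r_{k+1}}$, and using Lemma \ref{lem:out}, we have
\begin{equation}\label{incr}
|c_{k+1}-c_k|+|d_{k+1}-d_k|\le CE_k,\qquad E_0+|(c_0,d_0)-(\xi^B_p,\xi^B_y)|\le C\e .
\end{equation}

Let $\mathcal A_k$ be the annulus $r_{k+1}/50\le|(p,y)|\le r_k/2$. We write $\|g\|_k=\sup|g|+r_k^{1/2}[g]_{1/2}$, taken either on each side of $\Gamma^*$ in $\mathcal A_k$, or on the two arcs of $\Gamma^*\cap\mathcal A_k$. The symbols $\xi_p,\xi_y$ always refer to the variables $(p,y)$.

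\begin{lem}\label{lem:exc}
For all $k\ge0$,
\begin{gather}
E_k+\|(\xi_p,\xi_y)-(c_k,d_k)\|_k\le C\,\frac{s_k+2^{-k}\e}{M_k},\qquad |d_k|\le\frac C{\e M_k},\label{exc1}\\
\|1/m-c_k\|_k\le C\,\frac{s_k/\e+2^{-k}\e}{M_k}.\label{exc2}
\end{gather}
\end{lem}

\begin{proof}
The function $g=\xi-c_kp-d_ky$ solves
\begin{equation}\label{geq}
\dv\big((\mathbf a_0+\mathbf b)\nabla g\big)=-c_k\dv(\mathbf be_1).
\end{equation}
Note that $d_k$ does not appear on the right.

\smallskip\noindent\emph{I. Decay of the excess.} Let $g_0$ solve $\dv(\mathbf a_0\nabla g_0)=0$ in $\mathbb B_{r_k}$ with the same boundary values as $g$. By the energy estimate and \eqref{geo1}, the root mean square of $\nabla(g-g_0)$ is at most $C(\sigma E_k+s_k|c_k|)$.

The equation for $g_0$ can be differentiated in $p$ any number of times, and $\partial_z^2g_0=-\varrho\,\partial_p^2g_0$. So on $\mathbb B_{r_k/2}$,
\[
|\nabla g_0|+r_k|D^2g_0|\le C_0E_k,
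\]
with $C_0$ independent of $\kappa$. On $\mathbb B_{r_{k+1}}$ we replace $\nabla g_0$ by its value $(c',d')$ at the origin. We then replace $d'z$ by $d'y$, at a cost $C\sigma E_k$. Fixing $\kappa$ small in terms of $C_0$, and using that $\sigma$ is small, we obtain
\begin{equation}\label{decay}
E_{k+1}\le\tfrac1{10}E_k+Cs_k|c_k| .
\end{equation}

\smallskip\noindent\emph{II. Pointwise estimates.} Near $\Gamma^*\cap\mathcal A_k$, apply the rescaled Lemma \ref{lem:T} to \eqref{geq}, using \eqref{geo2}. In the rest of $\mathcal A_k$, $g$ solves an equation with constant coefficients in the variables $(p,y)$. Hence
\begin{equation}\label{pt1}
\|(\xi_p,\xi_y)-(c_k,d_k)\|_k\le C(E_k+s_k|c_k|).
\end{equation}
On the curve, $1/m=\xi_p+\eta_p\xi_y$ by \eqref{trace}. Therefore
\begin{equation}\label{pt2}
\|1/m-c_k\|_k\le C(E_k+s_k|c_k|+s_k|d_k|).
\end{equation}

\smallskip\noindent\emph{III. Induction.} Suppose that $E_j\le C_1(s_j+2^{-j}\e)/M_j$ for $j\le k$. By \eqref{incr}, this holds for $k=0$ if $C_1$ is large. By \eqref{geo3},
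\[
\sum_{j<k}\frac{s_j}{M_j}\le\frac{C\sigma}{\al}\sum_{j<k}\frac{M_j-M_{j+1}}{M_jM_{j+1}}\le\frac C{\e M_k}.
\]
So \eqref{incr} gives $|d_k|\le CC_1/(\e M_k)$. Since $s_k\le\e^2$, it follows that
\[
E_k+s_k|d_k|\le CC_1\e/M_k .
\]
Now \eqref{pt2} and the bound $m\ge M/4$ show that $|c_k|\le C/M_k$, with $C$ independent of $C_1$ once $C_1\e\le1$.

Insert this in \eqref{decay}. As $M_{k+1}\le M_k$ and $s_k\le2s_{k+1}$, the bound on $E_{k+1}$ follows if $C_1$ is a large absolute constant. The remaining assertions follow from \eqref{pt1} and \eqref{pt2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stat}}

Lemma \ref{lem:exc} bounds the increments of $c_k$ but does not give their sign. To find it, we test the equation against a dipole.

\smallskip\noindent\emph{I. A reciprocity identity.} We work in the variables $(p,z)$. The function
\[
Q=\frac{p}{p^2+\varrho z^2}
\]
solves $\dv(\mathbf a_0\nabla Q)=0$ away from the origin. Indeed it does so in each half-plane, and on $z=0$ it is continuous with $Q_z=0$.

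Let $\chi$ be a smooth, radial, non-increasing cutoff, equal to $1$ on $\mathbb B_{1/2}$ and supported in $\mathbb B_1$. Put $\chi_k=\chi(\cdot/r_k)$ and
\[
I_k[g]=\int\mathbf a_0\,(g\nabla Q-Q\nabla g)\cdot\nabla\chi_k .
\]
Since $Q$ is odd in $p$, we have $I_k[1]=I_k[z]=0$. By Poincar\'e's inequality, $|I_k[g]|$ is at most $C$ times the root mean square of $\nabla g$ on $\mathbb B_{r_k}$. In particular $|I_k[y]|\le Cs_k$.

By scaling, $I_k[p]$ is a constant $\iota$ independent of $k$. It equals $2\pi$ when $\e'=0$, so $\iota=2\pi+O(\e)$. Define
\[
v_k=\iota^{-1}I_k[\xi-d_ky]=c_k+O(E_k).
\]

Let $g=\xi-d_ky$, which solves \eqref{flat}, and let $\omega=\chi_k-\chi_{k+1}\ge0$. Test the equation for $g$ with $Q\omega$, test the equation for $Q$ with $g\omega$, and subtract. This gives
\[
I_{k+1}[g]-I_k[g]=-\int\mathbf b\nabla g\cdot\nabla(Q\omega)=c_k\int\varrho\,\eta_p\,\partial_z(Q\omega)+O(s_kE_k).
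\]
Integrating in $z$ on each side of $z=0$,
\[
\int\varrho\,\eta_p\,\partial_z(Q\omega)=\e'\int\frac{\eta_p(p)\,\omega(p,0)}p\,dp=2\e'\log(1/\kappa)\,\frac{\sigma a_k^\al}{m(a_k)}\,(1+O(\delta)).
\]
Here we used \eqref{geo2} and $\int\omega(p,0)|p|^{-1}dp=2\log(1/\kappa)$. Replacing $d_k$ by $d_{k+1}$ in $I_{k+1}[g]$ costs only $O(s_kE_k)$, by \eqref{incr}.

\smallskip\noindent\emph{II. Summation over the scales.} By \eqref{exc2} and (S), each of $c_k$, $v_k$ and $v_{k+1}$ equals $(1+O(\delta))/m(a_k)$. Divide the identity for $v_{k+1}-v_k$ by $v_kv_{k+1}$. Using $\sigma=\pi\al/\e$, \eqref{geo3} and \eqref{exc1}, we find
\[
\frac1{v_k}-\frac1{v_{k+1}}=\frac{\e'}\e\,(a_k^\al-a_{k+1}^\al)(1+O(\delta))+O\big(\sigma a_k^\al(\sigma+2^{-k}\e)\big).
\]
The sum of the last error term over all indices $\ge k$ is at most
\[
C(\sigma^2/\al+\sigma\e)a_k^\al\le C\e a_k^\al .
\]

Next, $M_ks_k=\sigma a_k^\al$, and $2^{-k}\le Ca_k^\al$ by \eqref{ge1note} below. So \eqref{exc1} and \eqref{exc2} imply
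\begin{equation}\label{mdev}
\|m-1/v_k\|_k\le CM_k(s_k/\e+2^{-k}\e)\le C\e a_k^\al .
\end{equation}
The lower bound on $a_k^\al$ used here comes from \eqref{geo1}, which gives
\begin{equation}\label{ge1note}
a_k^\al\ge c\,\kappa^{2k\al}\ge c\,2^{-k}.
\end{equation}
By \eqref{mdev}, $1/v_k\to\mu$. Summing over the scales therefore yields
\begin{equation}\label{vk}
\frac1{v_k}=\mu+\frac{\e'}\e a_k^\al+O(\delta a_k^\al).
\end{equation}
By \eqref{incr}, $1/v_0=B_{11}+O(\e)$, and $a_0^\al=1+O(\al)$. This gives the first part of \eqref{C1}.

For $r$ below a fixed constant, the arcs $r/2\le|a|\le2r$ lie in a single annulus $\mathcal A_k$. For these $r$, the second part of \eqref{C1} follows from \eqref{mdev} and \eqref{vk}. The bound on $m/m(r)-1$ follows from \eqref{mdev} and $m\ge|a|^\al/4$. The bound on $q'$ follows from \eqref{trace} and \eqref{exc1}, since $|p'|_r\le CM_k$.

On the rest of the curve, Lemma \ref{lem:out} and \eqref{trace} show that $p'-(BY')_1=O(\e)$ and $q'=O(1)$ in $C^{1/2}$. For the remaining $r\le1$ this means $|m-B_{11}|_r\le C\e$, while $r^\al=1+O(\al)$. So \eqref{C1} and \eqref{C2} hold in full.

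\smallskip\noindent\emph{III. The Hessian.} On $\mathcal A_k$, Lemma \ref{lem:exc} gives
\[
c/M_k\le\xi_p\le C/M_k,\qquad |\xi_y|\le C/(\e M_k),
\]
and $c\,r_k^\al\le M_k\le C$. In particular $|Y|\le C\e^{-1}|(p,y)|^{1/2}$ near the origin. So the set $\{|Y|\ge r\}$ meets only a bounded number of the annuli. The bound away from the vertex now follows from \eqref{hess} and Lemma \ref{lem:out}.

Finally, suppose that $\mu\ge\mu_0>0$. The first estimate in \eqref{exc1} is then bounded by $C(\mu_0)r_k^\al$. By \eqref{incr}, $(c_k,d_k)$ converges at the same rate. So $\nabla\xi$ is bounded in the vertex norm. The map $Y\mapsto(p,y)$ has bounded bi-Lipschitz constant, and by \eqref{hess} $D^2\phi$ is bounded in the vertex norm as well. \qed

\section{Finite-Time Blow-up}\label{sec:blow}

We first show that a tiny patch barely disturbs the background. In the next lemma all parameters except $\lambda$ are fixed, and constants may depend on them.

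\begin{lem}\label{lem:far}
Consider either a regular state with density $\rho_0^{\e'}$, or a regular solution with initial density $\rho_0^\e$ at a time $t\le4h$. The following hold as $\lambda\to0$, uniformly in $\e'$ and $t$.
\begin{itemize}
\item[(a)] $\|\nabla\varphi-\nabla\bar\varphi\|_{L^\infty}\to0$, and the displacement of every particle in the $X_2$ direction tends to zero.
\item[(b)] $\nabla\rho$ is bounded off $\Gamma_t$. For fixed $r>0$, if $\Omega_t$ lies within distance $r/2$ of $\gamma(t)$, then $D^2\varphi$ is bounded in $C^{1/2}(\{|X-\gamma(t)|\ge r\})$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\psi=\varphi-\bar\varphi$. In two dimensions,
\[
\dv\Big(\cof\Big(\frac{D^2\varphi+D^2\bar\varphi}2\Big)\nabla\psi\Big)=\rho-\bar\rho .
\]
The coefficient matrix is at least $\frac12\cof D^2\bar\varphi$, so $\|\nabla\psi\|_{L^2}\le C\|\rho-\bar\rho\|_{L^2}$.

Since $U_2=-\partial_1\psi$, we also have
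\[
(\partial_t+U\cdot\nabla)(\rho-\bar\rho)=\partial_1\psi\,\partial_2\bar\rho .
\]
By Gr\"onwall's inequality and \eqref{data}, $\|\nabla\psi\|_{L^2}\le C\lambda$. As $\psi$ is periodic and uniformly semiconvex, $\nabla\psi\to0$ uniformly. This proves (a). It also shows that, for small $\lambda$, the patch stays in $\{|X_2|\le\frac1{10}\}$, and $\rho=h^2$ on the rest of $\{|X_2|\le\frac15\}$.

For (b) we use Caffarelli's interior estimate \cite{Caf,Fig}. It states that if $\det D^2\varphi$ is bounded below and $C^{1/2}$ in a section of $\varphi$ comparable to a ball, then $D^2\varphi$ is bounded in $C^{1/2}$ on the section of half the height. By (a), the sections of $\varphi$ of any fixed small height are comparable to balls once $\lambda$ is small.

Let $K_0$ be a large constant. As long as $|\nabla\rho|\le K_0$ off $\Gamma_t$, the Hessian $D^2\varphi$ is bounded in $C^{1/2}(\{|X_2|\ge\frac16\})$. By (a) and interpolation, $|D^2\varphi-D^2\bar\varphi|\le1$ there when $\lambda$ is small. Off $\Gamma_t$, the gradient of $\rho$ is carried by particles that stay in this region. Hence $|\nabla\rho|\le C$ off $\Gamma_t$, with $C$ independent of $K_0$.

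Taking $K_0=2C$, the bound persists by continuity in time. A second application of Caffarelli's estimate completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C$ be the constant of Theorem \ref{thm:stat}. Fix $\delta$ so small that the theorem applies and $C\delta\le\frac1{10}$. Then fix $\e_0\le\delta$ with $C\e_0\le\delta/2$. Given $\e$ and $\al$, choose $h$ with $h^2\ll\e\sigma^2$. Finally let $\lambda$ be small.

Suppose that (G) holds and that $\mu\le6$ up to the present time. Put $R=c(h)/\lambda$, with $c(h)$ so small that $\{|Y|\le R\}$ lies within distance $\frac1{20}$ of $\gamma$. On this set,
\[
\nabla\phi-BY=(h\lambda)^{-1}G^T\big(\nabla\psi(X)-\nabla\psi(\gamma)\big).
\]
So Lemmas \ref{lem:motion} and \ref{lem:far} give (F) for small $\lambda$.

The region $\{|Y|\le cR\}$ contains a ball about $\gamma$ whose radius in the variable $X$ does not depend on $\lambda$. Theorem \ref{thm:stat} and Lemma \ref{lem:far}(b) therefore cover the whole torus between them, and give the following.

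\begin{itemize}
\item[($*$)] Under (G) and (S), a positive lower bound for $\mu$ bounds the size of the state in the vertex norm, in the sense of Proposition \ref{pr:local}.
\end{itemize}

\smallskip\noindent\emph{I. The initial state is regular.} Fix the curve $\Gamma_0$ and let $\e'$ increase from $0$ to $\e$. Hypothesis (G) holds trivially, and $B_{11}=\frac{17}4$. For $\e'=0$ the potential is $\bar\varphi$, and (S) holds with strict inequalities.

Whenever (S) holds, \eqref{C1} gives $3\le\mu\le5$ and $\frac12\le m/M\le2$. The other two inequalities of (S) hold with $\delta/2$ in place of $\delta$, by \eqref{C2}. By ($*$) and Proposition \ref{pr:local}(a), the state can be continued in $\e'$ by a step of fixed length, and it depends continuously on $\e'$. Hence (S) persists up to $\e'=\e$.

So $\rho_0^\e$ defines a regular state with vertex $0$, for which (S) holds strictly.

\smallskip\noindent\emph{II. The hypotheses propagate in time.} Let $[0,T_*)$ be the maximal interval of existence of the solution with a vertex. The quantities in (G) and (S) are continuous in time, by Proposition \ref{pr:local}(b). Suppose that (G) and (S) hold on $[0,t]$, where $t<T_*$ and $t\le4h$.

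Theorem \ref{thm:stat} applies with $\e'=\e$. It gives $|m-M|\le M/10$ and $\mu\le5$, together with the other two inequalities of (S) with $\delta/2$. So (S) holds strictly.

Differentiating \eqref{motion} in $a$ gives
\[
\partial_\tau Y_1'=h^2q',\qquad \partial_\tau Y_2'=h^2(\mu Y_1'-p').
\]
For $|a|\le2$ the last expression equals $-h^2(m-\mu)Y_1'$, and $|m-\mu|_r\le Cr^\al$ by \eqref{C1}. Together with \eqref{C2}, this yields
\[
|\partial_\tau Y'|_\out+|\partial_\tau Y_1'|_r+r^{-\al}|\partial_\tau Y_2'|_r\le Ch^2/\e .
\]
By the choice of $h$, (G) holds with $\sigma^2/2$ in place of $\sigma^2$. Hence (G) and (S) hold for all $t<\min(T_*,4h)$.

\smallskip\noindent\emph{III. Blow-up.} For these times, \eqref{C1} and \eqref{B11} give
\[
0<\mu\le(2-\tau/2)^2+\tfrac14-1+\tfrac1{10}+O(h^2).
\]
The right-hand side is negative at $\tau=3$. Therefore $T_*\le3h$.

Suppose that $\mu(t_n)\ge\mu_0>0$ along a sequence $t_n\uparrow T_*$. By ($*$) and Proposition \ref{pr:local}(b), the solution could be restarted at $t_n$ for a time independent of $n$. This contradicts maximality. So $\mu(t)\to0$ as $t\uparrow T_*$.

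At the vertex, $\phi_{11}=\mu$ and $\phi_{22}\ge(1-\e)/\mu$ on each side. Thus one eigenvalue of $D^2\varphi$ tends to zero and the other to infinity, which is (i). In particular the solution has no continuation as a regular solution. By uniqueness, it is the maximal regular solution of Theorem \ref{thm:lwp}.

Assertion (ii) follows from (G). Assertion (iii) follows from the bound away from the vertex in Theorem \ref{thm:stat} and from Lemma \ref{lem:far}(b).
\end{proof}

\section{Closing Remarks}\label{sec:close}

The construction involves no fine tuning. The proof uses the initial curve only through (G), so the conclusion persists under perturbations of $Y^0$ that satisfy (G) with $\sigma^2/4$ in place of $\sigma^2$.

The theorem also applies in three dimensions. The pressure $P(x_1,x_2,t)+x_3^2/2$ and the velocity $(u,0)$ solve the three-dimensional equations in the layer $\T^2\times(0,1)$ of \cite{LW}, with no flux through the boundary. This solution satisfies Cullen's stability principle, that is, convexity of the pressure. It becomes singular throughout the depth of the fluid at once, although its potential vorticity is bounded above and below.

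The singularity is weaker than a front, since the wind stays continuous while its gradient blows up. For such densities on the torus, a discontinuity is impossible.

Three limitations should be stated. The exponent $\al$ is small, and the argument says nothing about smooth interfaces. The jump across the interface is small, but the smooth background has a large density ratio. Finally, the jump is essential to the proof. We have not decided whether solutions with H\"older continuous density are global, nor whether weak solutions with bounded density are unique on $\T^2$. Theorem \ref{thm:main} does show that an approach to these questions cannot rest on controlling $D^2\varphi$ by the geometry of the level sets of $\rho$ in $C^{1,\al}$, as one does for the Euler equations.

\appendix
\section{Auxiliary Results: Local Existence and Uniqueness}

In this appendix $\|\cdot\|$ denotes either the $C^\al_\Gamma$ norm or, for states with a vertex, the vertex norm. Both are algebra norms up to a constant. Both are stable under bi-Lipschitz changes of variables that carry the curve and its vertex along.

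The \emph{size} of a state is a common bound for $1/\inf\rho$, $\|\rho\|$, $\|D^2\varphi\|$, the corresponding norm of the unit tangent of $\Gamma$, the chord-arc constant of $\Gamma$, and its length and the reciprocal of its length. Constants here depend only on $\al$ and the size. Theorem \ref{thm:lwp} follows from part (b) of the next proposition, by restarting.

\begin{pr}\label{pr:local}
For each regular state there is $\nu>0$, depending only on $\al$ and the size, such that the following hold in either norm.
\begin{itemize}
\item[(a)] Every $\tilde\rho$ of mean one with $\|\tilde\rho-\rho\|\le\nu$ defines a regular state with the same curve, and its Hessian depends continuously on $\tilde\rho$.
\item[(b)] The state is the initial value of a unique regular solution on $[0,\nu]$. The gradients $\nabla F$ and $\nabla f$ are $C^1$ in time in the norm $\|\cdot\|$.
\end{itemize}
\end{pr}

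\begin{proof}
\emph{I. The linear problem.} Let $(c^{ij})=\cof D^2\varphi$. For data $g_1,g_2$ of mean zero, consider the problem
\begin{equation}\label{lin}
c^{ij}\partial_iw_j=g_1,\qquad \partial_1w_2-\partial_2w_1=g_2,\qquad \int_{\T^2}w=0
\end{equation}
for a periodic vector field $w$. We claim that it has a unique solution, and that
\begin{equation}\label{linest}
\|\nabla w\|\le C(\|g_1\|+\|g_2\|).
\end{equation}

Write $w=\nabla\psi_1+J\nabla\psi_2$, so that $\Delta\psi_2=g_2$. The matrix $(c^{ij})$ is divergence free. Testing the first equation with $\psi_1$ therefore bounds $w$ in $L^2$. Eliminating $w_2$ gives
\begin{equation}\label{scal}
\partial_1\Big(\frac{c^{11}\partial_1w_1+2c^{12}\partial_2w_1}{c^{22}}\Big)+\partial_2^2w_1=\partial_1\Big(\frac{g_1-c^{12}g_2}{c^{22}}\Big)-\partial_2g_2 .
\end{equation}
The symmetric part of the coefficient matrix is $(c^{ij})/c^{22}$, so this equation is uniformly elliptic. The energy estimate and Lemma \ref{lem:T} bound $\nabla w_1$ in $C^\al_\Gamma$. Then \eqref{lin} expresses $\nabla w_2$ in terms of $\nabla w_1$ and the data.

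For the vertex norm, take a ball of radius $cr$ at distance $r$ from the vertex. We may assume that it either misses $\Gamma$ or is centred on $\Gamma$. In the second case we flatten $\Gamma$, which is $C^{1,1/2}$ there. Write \eqref{scal} as $\dv(\mathbf a\nabla w_1)=\dv\mathbf g$.

Let $\mathbf a^0$, $\mathbf g^0$ and $\nabla w^0$ be the one-sided values of $\mathbf a$, $\mathbf g$ and $\nabla w_1$ at the centre. The piecewise linear function $w^0$ is continuous and solves the frozen equation. Hence
\[
\dv\big(\mathbf a\nabla(w_1-w^0)\big)=\dv\big(\mathbf g-\mathbf g^0-(\mathbf a-\mathbf a^0)\nabla w^0\big).
\]
Normalise so that $\|g_1\|+\|g_2\|=1$. Then $\nabla(w_1-w^0)=O(r^\al)$ on the ball, and the vector field on the right is $O(r^\al)$ in the rescaled piecewise $C^{1/2}$ norm. Lemma \ref{lem:T} with $b=\frac12$ gives $r^{1/2}[\nabla w_1]_{1/2}\le Cr^\al$ on a smaller ball. This proves \eqref{linest} in both norms.

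If $(c^{ij})$ is the identity, \eqref{lin} has a solution in $H^1$, and the argument above gives its regularity. Existence in general follows by the method of continuity along the matrices $\cof(sD^2\varphi+(1-s)I)$, $0\le s\le1$.

\smallskip\noindent\emph{II. The nonlinear problem.} Let $\mathcal X$ be the affine space of Lipschitz maps $F$ with $F-\id$ periodic and $\|\nabla F\|<\infty$. For $F,f\in\mathcal X$ and $\tilde\rho$ of mean one, put
\[
\mathcal G(F,f,\tilde\rho)=\Big(\det\nabla f-\tilde\rho,\ \ \partial_1f\cdot\partial_2F-\partial_2f\cdot\partial_1F,\ \ \int_{\T^2}(f-F)\det\nabla F\Big).
\]
The first two components have mean zero.

Near $(\id,\nabla\varphi,\rho)$, the equation $\mathcal G=0$ says precisely the following: $f=\nabla\tilde\varphi(F)$ for a convex $\tilde\varphi$ with $\tilde\varphi-|X|^2/2$ periodic, and $\det\nabla f=\tilde\rho$.

The map $\mathcal G$ is polynomial, and its derivative in $f$ at this point is the operator in \eqref{lin}. By \eqref{linest} and the implicit function theorem, the equation has a locally unique solution $f=\Pi(F,\tilde\rho)$. The map $\Pi$ is smooth, and its domain and bounds depend only on $\al$ and the size. Taking $F=\id$ proves (a).

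For (b), solve the ordinary differential equation
\[
\partial_tF=J\big(F-\Pi(F,\rho)\big),\qquad F(0)=\id,
\]
in $\mathcal X$. Its solution is the flow of the Lipschitz divergence-free field $J(X-\nabla\tilde\varphi)$. So $\det\nabla F=1$ and $\det D^2\tilde\varphi=\rho\circ F^{-1}$, and we have a regular solution.

Conversely, any regular solution satisfies $\mathcal G(F,f,\rho)=0$. By continuity it lies on the graph of $\Pi$, so it solves the same ordinary differential equation. This gives uniqueness.
\end{proof}

\end{document}
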